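\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sx}{\mathsf x}
\newcommand{\sd}{\mathsf d}
\newcommand{\sT}{\mathsf T}
\newcommand{\fq}{\mathfrak q}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Unique continuation for wave equations with singular potentials]
{Unique continuation for wave equations with critically singular
potentials and the Gel'fand inverse problem}
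\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the unique continuation theorem of Tataru, H\"ormander and
Robbiano--Zuily, for wave operators which are analytic in time, to
Lipschitz metrics, first order coefficients in $L^n$ and potentials in
$L^{n/2}$. Here $n\ge3$ is the space dimension. None of these three
exponents can be lowered. We deduce that the Dirichlet spectral data on
any open piece of the boundary determine a compact Riemannian manifold,
an $L^{n/2}$ electric potential and, up to gauge, an $L^n$ magnetic
potential. Following an idea of Huang and Sogge, we localize in the time
frequency only and absorb the potentials using an inhomogeneous estimate
with $1/q'-1/q=2/n$. The Carleman weight is arranged so that Wolff's
lemma on measures can be used at the same time.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $g$ be a smooth Riemannian metric and let $V$ be bounded.
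Tataru~\cite{T95} proved that a solution of
\begin{equation}\label{i.1}
(\partial_t^2-\Delta_g+V(x))u=0
\end{equation}
which vanishes in a cylinder $(-T,T)\times\cO$, with $\cO$ open, must
vanish in the double cone
\begin{equation}\label{i.2}
\{(t,x):\ |t|+d_g(x,\cO)<T\}.
\end{equation}
This sharpened results of Robbiano~\cite{Ro} and H\"ormander~\cite{Ho92}.
It follows from a local theorem: solutions continue uniquely across
every non-characteristic hypersurface. The local theorem remains true
when the coefficients depend analytically on $t$; see
\cite{Ho97}, \cite{RZ} and \cite{T99}.

For elliptic equations one knows exactly how rough the coefficients may
be. Jerison and Kenig~\cite{JK} treated $V\in L^{n/2}$, and
Wolff~\cite{W} and Koch and Tataru~\cite{KT01} added Lipschitz metrics
and first order coefficients with the scaling of $L^n$. Our aim is to
prove the hyperbolic theorem at this level of regularity.

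Write $X=(t,x)=(x_0,x_1,\dots,x_n)$, with $n\ge3$ throughout, and let
\begin{equation}\label{i.3}
Lu=\sum_{j,k=0}^n\partial_j(g^{jk}\partial_ku)
+\sum_{j=0}^n\bigl(a_j\partial_ju+\partial_j(b_ju)\bigr)+Vu
\end{equation}
be defined near $X^*=(t^*,x^*)$. We assume that, for some ball $B$
centered at $x^*$, the coefficients are real analytic functions of $t$
near $t^*$ with values in the following Banach spaces:
\begin{equation}\label{i.4}
g^{jk}(t,\cdot)\in \mathrm{Lip}(B),\qquad
a_j(t,\cdot),\ b_j(t,\cdot)\in L^n(B),\qquad
V(t,\cdot)\in L^{n/2}(B).
\end{equation}
The main case is that of coefficients independent of $t$. The lower
order coefficients may be complex. The matrix $(g^{jk})$ is real and
symmetric, and at $X^*$ it satisfies
\begin{equation}\label{i.5}
(g^{jk})_{1\le j,k\le n}>0,\qquad \det (g^{jk})_{0\le j,k\le n}\le0 .
\end{equation}
The determinant is negative for wave operators and zero for
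Schr\"odinger operators.

\begin{theorem}\label{ucthm}
Assume \eqref{i.4} and \eqref{i.5}. Let $\Psi\in C^2$ be real-valued,
with
\[
\sum_{j,k=0}^n g^{jk}\,\partial_j\Psi\,\partial_k\Psi\ne0
\quad\text{at } X^*.
\]
Suppose that, in a neighborhood of $X^*$, $u\in H^1$ solves $Lu=0$ and
vanishes where $\Psi>\Psi(X^*)$. Then $u$ vanishes near $X^*$.
\end{theorem}

\begin{corollary}\label{cone}
Let $\Omega$ be a connected smooth $n$-manifold without boundary, with a
locally Lipschitz Riemannian metric $g$. Let
$\mathcal Lu=\Delta_gu+a\cdot\nabla u+\operatorname{div}(bu)+Vu$, where
$a,b\in L^n_{loc}$ and $V\in L^{n/2}_{loc}$ do not depend on $t$.
Suppose that $u\in L^2_{loc}((-T,T);H^1_{loc}(\Omega))$ vanishes in
$(-T,T)\times\cO$, where $\cO\neq\emptyset$ is open.
If $\partial_t^2u=\mathcal Lu$, then $u$ vanishes in \eqref{i.2}.
If $i\partial_tu+\mathcal Lu=0$, then $u\equiv0$.
\end{corollary}

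The theorems in \cite{T95}, \cite{Ho97}, \cite{RZ} and \cite{T99}, and
their quantitative forms in \cite{BKL} and \cite{LL}, concern bounded
lower order terms and rest on $L^2$ Carleman estimates. Together with
Sobolev's inequality such estimates tolerate some unbounded potentials,
but even in the elliptic case they do not reach the scale invariant
classes in \eqref{i.4}. The $L^p$ Carleman estimates for wave operators
of Dos Santos Ferreira~\cite{DSF} and Koch and Tataru~\cite{KT05} allow
critical potentials, but they require a strongly pseudoconvex
hypersurface and so do not give \eqref{i.2}. To our knowledge
Theorem~\ref{ucthm} is new even for the flat equation \eqref{i.1} with
$V\in L^{n/2}$.

Tataru's theorem is the analytic input in the solution of Gel'fand's
inverse spectral problem, and Corollary~\ref{cone} lets us solve this
problem for critically singular potentials. Let $(M,g)$ be a smooth,
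compact, connected $n$-manifold with boundary. Let $A\in L^n$ be a real
one-form and $V\in L^{n/2}$ a real function, and put
\[
\fq(u,v)=\int_M\bigl(\langle du+iAu,\,dv+iAv\rangle_g+Vu\bar v\bigr)\,
d\mathrm{Vol},\qquad u,v\in H^1(M).
\]
Each of $A$, $V$ is a bounded term plus a term of small norm, so
$\fq+\lambda$ is coercive on $H^1(M)$ for large $\lambda$. The
restriction of $\fq$ to $H^1_0(M)$ therefore defines a self-adjoint
operator $H$, with eigenvalues $\lambda_k$ and an orthonormal basis of
eigenfunctions $e_k$. For $u$ in the domain of $H$, the Neumann data are
defined by
\begin{equation}\label{i.6}
\langle Nu,\varphi\rangle=\fq(u,\varphi)-(Hu,\varphi),\qquad
\varphi\in H^1(M).
\end{equation}
This depends only on $\varphi|_{\partial M}$. The restriction of $Nu$ to
an open set $\Gamma\subset\partial M$ is obtained by taking
$\varphi|_{\partial M}\in C_0^\infty(\Gamma)$.

\begin{theorem}\label{invthm}
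Let $(M_i,g_i,A_i,V_i)$, $i=1,2$, be as above. Let $\Gamma$ be a
nonempty open subset of $\partial M_1$, identified by a diffeomorphism
with an open subset of $\partial M_2$. Suppose that, for some choice of
orthonormal eigenbases,
\begin{equation}\label{i.7}
\lambda_k^1=\lambda_k^2\quad\text{and}\quad
N_1e_k^1=N_2e_k^2\ \text{ on }\Gamma,\qquad k=1,2,\dots
\end{equation}
Then there is an isometry $\Phi:M_2\to M_1$ which is the identity on
$\Gamma$, and there is $\vartheta\in W^{1,n}(M_2)$ with $|\vartheta|=1$
and $\vartheta|_\Gamma=1$, such that
\[
V_2=V_1\circ\Phi,\qquad A_2=\Phi^*A_1+i\bar\vartheta\,d\vartheta .
\]
\end{theorem}

For smooth coefficients this comes from the boundary control method of
Belishev~\cite{Be} and Belishev and Kurylev~\cite{BK}; see \cite{KKL},
and see \cite{Lu} for a recent stability theorem with interior data and
Lipschitz potentials. A second approach goes back to Nachman, Sylvester
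and Uhlmann~\cite{NSU} and Novikov~\cite{No}. It was extended to
$V\in L^p$, $p>n/2$, by P\"aiv\"arinta and Serov~\cite{PS} and to
$V\in L^{n/2}$ by Pohjola~\cite{Po}. These last results are for a known
Euclidean domain, with $A=0$ and data on the whole boundary.
Theorem~\ref{invthm} removes all three restrictions.

Our method comes from the proof by Huang and Sogge~\cite{HS} of
Strichartz estimates for $-\Delta_g+V$ with $V\in L^{n/2}$. They
observed that spatial frequency cut-offs are hard to reconcile with a
singular potential, and used cut-offs in the time frequency instead.
An inhomogeneous estimate for the operator without potential then
absorbs $V$, provided it holds with the exponents
\begin{equation}\label{i.8}
q=\frac{2n}{n-2},\qquad q'=\frac{2n}{n+2},\qquad
\frac1{q'}-\frac1q=\frac2n .
\end{equation}
We keep this meaning of $q$ throughout.

We apply this scheme with Tataru's Gaussian cut-off
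$Q=e^{-\eta hD_t^2/2}$. Up to exponentially small errors, $Q$ lets us
replace $t$ and $hD_t$ by bounded, almost commuting operators. The
conjugated wave operator then becomes an elliptic operator in $x$ acting
on $L^2(\R_t)$-valued functions. Our main estimate,
Theorem~\ref{mainthm}, is an $L^{q'}_xL^2_t\to L^q_xL^2_t$ bound for
this operator. It handles $V$, but not first order terms in $L^n$. For
those we choose coordinates in which the weight is a function of $t$
plus a function of $x$. Tilting the weight by a linear function of $x$
then leaves the cut-off untouched, and we can adapt Wolff's
argument~\cite{W}.

In \S2 we prove the main estimate. Theorem~\ref{ucthm} and
Corollary~\ref{cone} are derived from it in \S3, and
Theorem~\ref{invthm} in \S4. In \S5 we explain why the hypotheses are
sharp. Two standard facts are proved in an appendix.

\section{Carleman estimates at low time frequency}

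Fix a real symmetric matrix $G=(G^{jk})_{0\le j,k\le n}$ satisfying
\eqref{i.5}, and an index $\iota\in\{0,1\}$ with
\[
\gamma=G^{\iota\iota}\ne0 .
\]
Let $G'$ be the spatial block of $G$. We use two parameters
$0<h\ll\eta\ll1$. In this section implicit constants depend only on $G$
and $n$, unless a subscript $\eta$ is shown. The weight will be
\begin{equation}\label{m.1}
\phi(X)=x_\iota+\tfrac12x_\iota^2-\eta|X|^2=\sum_{j=0}^n\phi_j(x_j),
\qquad \phi_j'(s)=\delta_{j\iota}(1+s)-2\eta s .
\end{equation}

We work in the variable $y=x/h$, with functions
$w:\R^n_y\to\cH=L^2(\R_t)$. We write $|w(y)|$ for the norm in $\cH$, and
$\|w\|_r$, $\|w\|_{H^s}$ for the norms in $L^r(\R^n;\cH)$ and
$H^s(\R^n;\cH)$. The symbols $\nabla$ and $D=-i\nabla$ refer to $y$.

Fix a real $m_1\in C_0^\infty(\R)$ with $m_1(s)=s$ for $|s|\le1$, and
let $m(s)=\eta\, m_1(s/\eta)$. Put
\[
\sx_0=m(t),\quad \sd_0=m(hD_t),\quad \sT=\sx_0+i\eta\sd_0,
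\qquad \sx_j=m(hy_j),\quad \sd_j=D_j\quad(j\ge1).
\]
The operators $\sx_j$, $\sd_0$ and $\sT$ have norm $O(\eta)$, which we
take to be at most $1/2$. Since $\|m'\|_\infty$ and
$\int|s\,\hat m(s)|\,ds$ do not depend on $\eta$, Young's inequality
gives $\|[\sx_0,\sd_0]\|\lesssim h$.

Suppose that $\kappa\in\R^n$ and functions $g_l^{jk}$ on $\R^n$ are
given, with
\begin{equation}\label{m.2}
|\kappa|\le\eta,\qquad
\sum_{l\ge0}2^l\bigl(\|g^{jk}_l\|_\infty
+\|\nabla g^{jk}_l\|_\infty\bigr)\le\eta .
\end{equation}
The operator that we study is
\begin{equation}\label{m.3}
P=\sum_{j,k=0}^n\zeta_j
\Bigl(G^{jk}+\sum_{l\ge0}g_l^{jk}(hy)\sT^l\Bigr)\zeta_k,
\end{equation}
where
\[
\zeta_0=\sd_0+i\phi_0'(\sT),\qquad
\zeta_j=\sd_j+i\phi_j'(\sx_j)+i\kappa_j\quad(j\ge1).
\]
Finally, let $\Theta=m'(t)m'(hD_t)$ if $\iota=0$, and $\Theta=m'(hy_1)$
if $\iota=1$.

\begin{theorem}\label{mainthm}
Let $\eta$ be small, depending on $G$, and let $h\le h_0(\eta)$. Suppose
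that $w\in H^1$ and $Pw=f_0+\sum_{j=1}^nD_jf_j+e$, and put
\[
\cN=\sum_{j=0}^n\|f_j\|_{q'}+\sum_{j=1}^n\|f_j\|_2
+h^{-1/4}\|e\|_{H^{-1}} .
\]
Then for every set $E\subset\R^n$ of finite measure
\begin{equation}\label{m.4}
\|w\|_q+(1+|E|)^{-\frac1{n+2}}
\bigl\|\,|w|+|\nabla w|\,\bigr\|_{L^2(E)}
\lesssim \cN+\|(I-\Theta)w\|_2 .
\end{equation}
\end{theorem}

To keep track of the coefficients, let $\cA$ be the algebra of series
$c=\sum_\Pi c_\Pi(y)\Pi$, where $\Pi$ runs over the words in $\sx_0$ and
$\sd_0$ (including the empty word), the $c_\Pi$ are scalar functions,
and
\[
\|c\|_\cA=\sum_\Pi\bigl(\|c_\Pi\|_\infty
+h^{-1}\|\nabla c_\Pi\|_\infty\bigr)<\infty .
\]
This norm is submultiplicative and invariant under adjoints. The
commutator of two words of lengths $l$ and $l'$ has operator norm
$O(h\,ll'2^{-l-l'})$. Hence, in the operator norm on $\cH$,
\begin{equation}\label{m.5}
\|c(y)\|\le\|c\|_\cA,\qquad \|\nabla c(y)\|\lesssim h\|c\|_\cA,\qquad
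\|[c(y),c'(y)]\|\lesssim h\|c\|_\cA\|c'\|_\cA .
\end{equation}
Let $\zeta_j^0=\sd_j+i\delta_{j\iota}(1+\sx_\iota)$ and
$P_0=\sum G^{jk}\zeta_j^0\zeta_k^0$. We have
$\|\zeta_j-\zeta_j^0\|_\cA\lesssim\eta$ and $\|\sT^l\|_\cA\le2^l$.
Therefore
\begin{equation}\label{m.6}
\begin{gathered}
P=\sum_{|\alpha|,|\beta|\le1}D^\alpha c_{\alpha\beta}D^\beta,\qquad
P_0=\sum_{|\alpha|,|\beta|\le1}D^\alpha c^0_{\alpha\beta}D^\beta,\\
\|c^0_{\alpha\beta}\|_\cA\lesssim1,\qquad
\|c_{\alpha\beta}-c^0_{\alpha\beta}\|_\cA\lesssim\eta .
\end{gathered}
\end{equation}

We begin with an $L^2$ estimate. The integration by parts in its proof
is the classical one for $C^1$ coefficients; see
\cite[Chapter VIII]{Ho63}.

\begin{proposition}\label{L2prop}
For $\eta$ and $h$ as in Theorem~\ref{mainthm} and $w\in H^1$,
\begin{equation}\label{m.7}
h^{1/2}\|w\|_{H^1}\lesssim\|Pw\|_{H^{-1}}+h^{1/2}\|(I-\Theta)w\|_2 .
\end{equation}
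\end{proposition}

\begin{proof}
By \eqref{m.5} and \eqref{m.6},
\[
\|(P-G'(D,D))w\|_{H^{s-2}}\lesssim\eta\|w\|_{H^s}+\|w\|_{H^{s-1}},
\qquad s=1,2.
\]
A Neumann series then shows that, for a large constant $K$ and small
$\eta$,
\begin{equation}\label{m.8}
P+K:H^s\to H^{s-2}\ \text{ has a uniformly bounded inverse},
\qquad s=1,2 .
\end{equation}
We first prove that
\begin{equation}\label{m.9}
h^{1/2}\|w\|_{H^2}\lesssim\|Pw\|_2+h^{1/2}\|(I-\Theta)w\|_2,
\qquad w\in H^2 .
\end{equation}
By density we may take $w$ smooth.

Let $\mathsf b=\sum_kG^{\iota k}\sd_k$. Then $P_0=S_1+iS_2$ with the
symmetric operators
\[
S_1=\sum G^{jk}\sd_j\sd_k-\gamma(1+\sx_\iota)^2,\qquad
S_2=\mathsf b(1+\sx_\iota)+(1+\sx_\iota)\mathsf b .
\]
In the variables $(t,x)$ these are $h$-pseudodifferential operators with
smooth symbols. Let $b$ be the symbol of $\mathsf b$ and $\theta$ the
principal symbol of $\Theta$. The Poisson bracket of the principal
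symbols of $S_1$ and $S_2$ is $4(b^2+\gamma^2(1+m(x_\iota))^2)\theta$.
By the symbol calculus \cite[Chapter 4]{Z},
\[
i[S_1,S_2]=4h\bigl(\mathsf b^2+\gamma^2(1+\sx_\iota)^2\bigr)\Theta
+O_\eta(h^2)
\]
as operators from $H^2$ to $H^{-2}$. It follows that
\begin{multline}\label{m.10}
\|P_0w\|_2^2-\|P_0^*w\|_2^2=2\langle i[S_1,S_2]w,w\rangle\\
\ge2\gamma^2h\|w\|_2^2-Ch\|(I-\Theta)w\|_2\|w\|_{H^2}
-C_\eta h^2\|w\|_{H^2}^2 .
\end{multline}

For $B=\sum_{|\alpha|\le2}c_\alpha D^\alpha$ put
$B^\dagger=\sum c_\alpha^*D^\alpha$ and
$\|B\|_\cA=\sum\|c_\alpha\|_\cA$. For two such operators we claim that
\begin{equation}\label{m.11}
|\langle B_1w,B_2w\rangle-\langle B_2^\dagger w,B_1^\dagger w\rangle|
\lesssim h\|B_1\|_\cA\|B_2\|_\cA\|w\|_{H^2}^2 .
\end{equation}
By the last bound in \eqref{m.5}, it is enough to compare
$\langle cD^\alpha w,D^\beta w\rangle$ with
$\langle cD^\beta w,D^\alpha w\rangle$ for $c\in\cA$. We pass from one
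to the other in at most two steps. Each step either moves one derivative
to a side which carries at most one, or exchanges two derivatives by
\[
\langle cD_jv,D_kv'\rangle-\langle cD_kv,D_jv'\rangle
=\langle (D_kc)D_jv-(D_jc)D_kv,\,v'\rangle .
\]
Each error contains one derivative of $c$ and at most two derivatives of
each copy of $w$. So \eqref{m.5} gives \eqref{m.11}.

Commuting the derivatives in \eqref{m.6} to the right, we find
\[
P_0=B_0+O(h),\qquad P_0^*=B_0^\dagger+O(h),\qquad P=P_0+B+O(h)
\]
as operators from $H^2$ to $L^2$, where $\|B_0\|_\cA\lesssim1$ and
$\|B\|_\cA\lesssim\eta$. Expanding the squares and using \eqref{m.11},
\[
\|(P_0+B)w\|_2^2-\|(P_0^*+B^\dagger)w\|_2^2
=\|P_0w\|_2^2-\|P_0^*w\|_2^2+O(\eta h)\|w\|_{H^2}^2 .
\]
With \eqref{m.10} this yields
\[
h\|w\|_2^2\lesssim\|Pw\|_2^2+h\|(I-\Theta)w\|_2\|w\|_{H^2}
+(\eta h+C_\eta h^2)\|w\|_{H^2}^2 .
\]
By \eqref{m.8}, $\|w\|_{H^2}\lesssim\|Pw\|_2+\|w\|_2$. Taking first
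$\eta$ and then $h$ small, we obtain \eqref{m.9}.

Now let $w\in H^1$ and $v=(P+K)^{-1}Pw$, so that
$\|v\|_{H^1}\lesssim\|Pw\|_{H^{-1}}$. Since $(P+K)(w-v)=Kw\in L^2$, we
have $w-v\in H^2$ by \eqref{m.8}. Also $P(w-v)=Kv$. Applying \eqref{m.9}
to $w-v$ gives \eqref{m.7}.
\end{proof}

Estimate \eqref{m.7} controls errors of size $h^{1/2}$, and this is the
cost of freezing the coefficients at the right scale. In the spatial
variables this device is used in \cite{W} and \cite{KT01}. Here we also
freeze $t$ and $hD_t$. We state two lemmas and prove them at the end of
the section. Let $\cH'=L^2(\R^{n+2}_\omega)$ and
\begin{equation}\label{m.12}
p^0(\xi)=G'(\xi,\xi)-\gamma+2i\sum_{k=1}^nG^{\iota k}\xi_k,
\qquad\xi\in\R^n .
\end{equation}

\begin{lemma}\label{freeze}
There are isometries $J(y):\cH\to\cH'$ with
$\|\nabla J\|\lesssim h^{1/2}$, and complex quadratic polynomials
$p_\omega(\xi)$ whose coefficients are within $O(\eta)$ of those of
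$p^0$, such that
\begin{equation}\label{m.13}
\|JP-p_\omega(D)J\|_{H^1\to H^{-1}}
+\|PJ^*-J^*p_\omega(D)\|_{H^1\to H^{-1}}\lesssim h^{1/2}.
\end{equation}
\end{lemma}

For $\cH'$-valued functions of $y$ define
\[
\Lambda_\omega(\xi)=|p_\omega(\xi)|+h^{1/2},\qquad
\|f\|_Y=\|\Lambda_\omega(D)^{1/2}f\|_2,\qquad
\|f\|_{Y^*}=\|\Lambda_\omega(D)^{-1/2}f\|_2 .
\]
For the conjugated Laplacian, the $L^q$ bound in the next lemma goes
back to Kenig, Ruiz and Sogge~\cite{KRS}; see also Haberman~\cite{Ha}.

\begin{lemma}\label{embed}
We have
\begin{equation}\label{m.14}
\|f\|_q+h^{1/4}\|f\|_{H^1}
+(1+|E|)^{-\frac1{n+2}}\bigl\|\,|f|+|\nabla f|\,\bigr\|_{L^2(E)}
\lesssim\|f\|_Y,
\end{equation}
as well as
\begin{equation}\label{m.15}
\|f\|_{Y^*}\lesssim\min\bigl(\|f\|_{q'},\,h^{-1/4}\|f\|_{H^{-1}}\bigr),
\qquad \|\nabla f\|_{Y^*}\lesssim\|f\|_{q'}+\|f\|_2 .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
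Multiplication by $J$ and by $J^*$ is bounded on $H^1$ and on $H^{-1}$.
Let $F=Pw$. Since $JD_jf_j=D_j(Jf_j)-(D_jJ)f_j$, \eqref{m.15} gives
$\|JF\|_{Y^*}\lesssim\cN$.

The symbol $r_\omega=\bar p_\omega/(|p_\omega|^2+h)$ satisfies
\[
|r_\omega|\lesssim\Lambda_\omega^{-1},\qquad
|1-p_\omega r_\omega|\lesssim h^{1/4}\Lambda_\omega^{-1/2}.
\]
Thus $v=r_\omega(D)JF$ obeys
$h^{1/4}\|v\|_{H^1}\lesssim\|v\|_Y\lesssim\cN$. Since $J^*J=I$,
\[
PJ^*v-F=(PJ^*-J^*p_\omega(D))v+J^*\bigl(p_\omega r_\omega-1\bigr)(D)JF,
\]
and both terms on the right are $O(h^{1/4}\cN)$ in $H^{-1}$. Applying
\eqref{m.7} to $w-J^*v$, we conclude that
\begin{equation}\label{m.16}
h^{1/4}\|w\|_{H^1}\lesssim\cN+\|(I-\Theta)w\|_2 .
\end{equation}

Next, $\Lambda_\omega^{1/2}\le|p_\omega|\Lambda_\omega^{-1/2}+h^{1/4}$.
So by \eqref{m.13} and \eqref{m.15},
\[
\|Jw\|_Y\le\|p_\omega(D)Jw\|_{Y^*}+h^{1/4}\|w\|_2
\lesssim\|JF\|_{Y^*}+h^{1/4}\|w\|_{H^1}.
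\]
Finally, $|w|=|Jw|$ and $|\nabla w|\lesssim|\nabla (Jw)|+|Jw|$ at every
point. Hence \eqref{m.4} follows from \eqref{m.14} and \eqref{m.16}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{freeze}]
Let $\psi_h(t)=(\pi h)^{-1/4}e^{-t^2/2h}$ and
\[
\mathcal Tv(s,\sigma)=(2\pi h)^{-1/2}
\int e^{-it\sigma/h}\psi_h(t-s)v(t)\,dt .
\]
By Plancherel's theorem in $\sigma$, $\mathcal T$ is an isometry from
$\cH$ to $L^2(\R^2)$, and
\[
\|(\mathcal T\sx_0-m(s)\mathcal T)v\|^2
=\iint|m(t)-m(s)|^2\psi_h(t-s)^2|v(t)|^2\,dt\,ds\lesssim h\|v\|^2 .
\]
Up to a unimodular factor, $\mathcal Tv(s,\sigma)$ equals
$\mathcal T\tilde v(\sigma,-s)$, where $\tilde v$ is the unitary
semiclassical Fourier transform of $v$. So
$\|\mathcal T\sd_0-m(\sigma)\mathcal T\|\lesssim h^{1/2}$ as well. For a
word $\Pi$ of length $l$, let $\Pi^\flat$ be the result of replacing
$\sx_0$ by $m(s)$ and $\sd_0$ by $m(\sigma)$. Telescoping gives
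$\|\mathcal T\Pi-\Pi^\flat\mathcal T\|\lesssim l2^{-l}h^{1/2}$.

Write $\omega=(z,s,\sigma)\in\R^n\times\R^2$ and set
\[
J(y)v(\omega)=(h/\pi)^{n/4}e^{-h|y-z|^2/2}\,\mathcal Tv(s,\sigma),
\qquad
c^\flat(\omega)=\sum_\Pi c_\Pi(z)\Pi^\flat(s,\sigma).
\]
Then $J(y)$ is an isometry and $\|\nabla J\|\lesssim h^{1/2}$. Since
$\sum_\Pi|c_\Pi(y)-c_\Pi(z)|\le h|y-z|\,\|c\|_\cA$, we have
\[
\|J(y)c(y)-c^\flat J(y)\|\lesssim h^{1/2}\|c\|_\cA .
\]
Let $p_\omega(\xi)=\sum c_{\alpha\beta}^\flat(\omega)\xi^{\alpha+\beta}$.
Its coefficients are within $O(\eta)$ of those of $p^0$, by \eqref{m.6}
and the bound $|m|\lesssim\eta$. The identity
\[
JD^\alpha cD^\beta-D^\alpha c^\flat D^\beta J
=[J,D^\alpha]cD^\beta+D^\alpha(Jc-c^\flat J)D^\beta
+D^\alpha c^\flat[J,D^\beta]
\]
now gives the first bound in \eqref{m.13}. Since
$(c^*)^\flat=\overline{c^\flat}$, the same argument applies to $P^*$ and
$\bar p_\omega$. Taking adjoints gives the second bound.
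\end{proof}

\begin{proof}[Proof of Lemma~\ref{embed}]
Since $q'\le2\le q$, Minkowski's inequality reduces matters to scalar
$f$ and a fixed $p=p_\omega$, provided the constants are uniform. The
set $\{|p|\le2\}$ lies in a fixed ball, and
$|p|\gtrsim1+|\xi|^2$ where $|p|\ge1/2$. The main point is that
\begin{equation}\label{m.17}
\|f\|_q\lesssim\sigma^{\frac12+\frac1n}\|f\|_2
\quad\text{if }\ \supp\hat f\subset\{|p|\le\sigma\},\quad0<\sigma\le1 .
\end{equation}

If $\sigma$ is bounded below, this is Bernstein's inequality. If
$\sigma$ is small and $\gamma<0$, the set $\{|p|\le\sigma\}$ is empty.
So let $\sigma$ be small and $\gamma>0$. The vector
$(G^{\iota k})_{k\ge1}$ is not zero, since otherwise $\iota=0$ and $G$
would be positive definite, contrary to \eqref{i.5}. After a rotation,
$\operatorname{Im}p^0$ is a positive multiple of $\xi_1$. Write
$\xi=(\xi_1,\xi')$. On a large fixed ball we then have
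$\partial_1\operatorname{Im}p\approx1$, and the zero set of
$\operatorname{Im}p$ is a graph $\xi_1=F(\xi')$ with $F=O(\eta)$ in each
$C^k$. The function $\operatorname{Re}p(F(\xi'),\xi')$ is a small smooth
perturbation of $G'((0,\xi'),(0,\xi'))-\gamma$. Its zero set
$\Sigma\subset\R^{n-1}$ is therefore a small smooth perturbation of an
ellipsoid. If $|p(\xi)|\le2\sigma$, then
$|\xi_1-F(\xi')|+\operatorname{dist}(\xi',\Sigma)\lesssim\sigma$.

Choose $0\le\beta\in C_0^\infty(\{z\in\mathbb C:|z|<2\})$ equal to one
on the unit disc, and let
\[
k(y_1,\xi')=(2\pi)^{-1}\int e^{iy_1\xi_1}\beta(p(\xi)/\sigma)\,d\xi_1 .
\]
Integration by parts gives $|k|\lesssim\sigma(1+\sigma|y_1|)^{-2}$, and
$k$ vanishes unless $\operatorname{dist}(\xi',\Sigma)\lesssim\sigma$.
Now $q$ is the Stein--Tomas exponent in $\R^{n-1}$. By the Stein--Tomas
theorem \cite[Chapter IX]{St}, the Fourier projection onto an
$O(\sigma)$-neighborhood of $\Sigma$ has
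$L^2(\R^{n-1})\to L^q(\R^{n-1})$ norm $O(\sigma^{1/2})$, uniformly under
small smooth perturbations of $\Sigma$. Hence
\[
\|k(y_1,D')\|_{L^{q'}(\R^{n-1})\to L^q(\R^{n-1})}
\lesssim\sigma^2(1+\sigma|y_1|)^{-2}.
\]
By Young's inequality in $y_1$, the operator $\beta(p(D)/\sigma)$ has
$L^{q'}(\R^n)\to L^q(\R^n)$ norm $O(\sigma^{2-2/q})=O(\sigma^{1+2/n})$.
A $TT^*$ argument gives \eqref{m.17}.

Split $f=f_\infty+\sum_\sigma f_\sigma$, where $\sigma\le1$ is dyadic,
by restricting $\hat f$ to the sets $\{\Lambda>1\}$ and
$\{\sigma/2<\Lambda\le\sigma\}$. Then
\[
\|f_\infty\|_{H^1}\lesssim\|f\|_Y,\qquad
\|f_\sigma\|_{H^1}\lesssim\sigma^{-1/2}\|f\|_Y,\qquad
\|f_\sigma\|_q+\|\nabla f_\sigma\|_q\lesssim\sigma^{1/n}\|f\|_Y .
\]
Summing in $\sigma$, and using Sobolev's inequality for $f_\infty$, we
get $\|f\|_q\lesssim\|f\|_Y$. The bound on $E$ follows from H\"older's
inequality and
\[
\sum_\sigma\min\bigl(\sigma^{-1/2},(\sigma|E|)^{1/n}\bigr)
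\lesssim|E|^{\frac1{n+2}} .
\]
The $H^1$ bound holds since $\Lambda\gtrsim h^{1/2}(1+|\xi|^2)$. This
proves \eqref{m.14}. The first part of \eqref{m.15} follows by duality,
and the second from the first and
$|\xi|\Lambda^{-1/2}\lesssim\Lambda^{-1/2}+1$.
\end{proof}

\section{Unique continuation across non-characteristic hypersurfaces}

We first put Theorem~\ref{ucthm} in a normal form. Take $X^*=0$ and
$\Psi(0)=0$, and let $\ell$ be the linear part of $\Psi$. If $\ell$ does
not depend on $t$, a linear change of $x$ makes $\ell=x_1$. Otherwise we
take $\ell$ as the new time variable and keep $x$. This does not change
the spatial block of $(g^{jk})$, so \eqref{i.5} is preserved. So is
\eqref{i.4}, on a smaller ball, as one sees by substituting
$\alpha t+\beta\cdot x$ for $t$ in the power series of the coefficients.
Thus $\ell=x_\iota$ with $\iota\in\{0,1\}$, and $G=(g^{jk}(0))$ is as in
\S2. This choice of coordinates is the reason that the weight
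\eqref{m.1} has no terms mixing $t$ and $x$. We fix $\eta$ as in
Theorem~\ref{mainthm}.

Next we dilate, replacing $u(X)$ by $u(\rho X)$. For small $\rho$ the
equation holds in $|X|<1$, with
\[
g^{jk}=G^{jk}+\sum_l g_l^{jk}(x)t^l,\qquad a_j=\sum_l a_{j,l}(x)t^l,
\]
and similar series for $b_j$ and $V$. Put
\[
\cV=\sum_l|V_l|,\qquad\cW=\sum_{j,l}\bigl(|a_{j,l}|+|b_{j,l}|\bigr)
\quad\text{for }|x|<1,
\]
and $\cV=\cW=0$ elsewhere. The $L^n$ and $L^{n/2}$ norms are scale
invariant, so $\|\cV\|_{n/2}+\|\cW\|_n\to0$ as $\rho\to0$. We choose
$\rho$ so that this sum is small compared with the reciprocal of the
constant in \eqref{m.4}. After cutting off the $g_l^{jk}$ outside the
unit ball, we may also assume the second bound in \eqref{m.2}. Finally,
we may assume that $x_\iota\le\eta|X|^2/4$ on $\supp u$, which implies
\begin{equation}\label{d.1}
\phi\le-\tfrac\eta2|X|^2\quad\text{on }\supp u .
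\end{equation}

Let $\chi\in C_0^\infty(\{|X|<\eta/2\})$ equal one for $|X|\le\eta/4$,
and let $U=\chi u$. By Sobolev's inequality in $x$, $\cW u$ is locally
in $L^2$. Hence
\begin{equation}\label{d.2}
LU=R+\sum_{j=0}^n\partial_jR_j,
\end{equation}
where $R,R_j\in L^2$ are supported in
$\{|X|\le\eta/2,\ \phi\le-\eta^3/32\}$.

The cut-off in the time frequency is
\[
Q=e^{-\eta hD_t^2/2}.
\]
It commutes with every function of $x$. The next lemma shows that it
also intertwines $t$ and $hD_t$ with the bounded operators of \S2.

\begin{lemma}\label{error}
Let $f\in\cH$ have norm one and be supported in $|t|\le\eta/2$. Then,
uniformly in $f$ and in $l\ge0$, the following are
$O_\eta(e^{-\eta^3/4h})$ in $\cH$:
\[
(hD_t-\sd_0)Qf,\qquad(I-m'(t)m'(hD_t))Qf,\qquad Q(t^lf)-\sT^lQf .
\]
\end{lemma}

\begin{proof}
The functions $s-m(s)$ and $1-m'(s)$ vanish for $|s|\le\eta$ and grow at
most linearly. As a function of $\sigma=hD_t$, $Q$ is
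$e^{-\eta\sigma^2/2h}$. This gives the bound for $(hD_t-\sd_0)Qf$ and
$(1-m'(hD_t))Qf$. The kernel of $Q$ is
$(2\pi\eta h)^{-1/2}e^{-(t-s)^2/2\eta h}$. By Young's inequality and the
support of $f$, the same bound holds for $(t-\sx_0)Qf$ and
$(1-m'(t))Qf$. This proves the first two assertions. Since
$Qt=(t+i\eta hD_t)Q$, it also proves the third for $l=1$. For general
$l$ we use $\|\sT\|\le1/2$ and
\[
Qt^l-\sT^lQ=\sum_{k<l}\sT^k(Qt-\sT Q)t^{l-1-k}.\qedhere
\]
\end{proof}

We shall also need the following result of Wolff \cite[Lemma 1]{W}.

\begin{lemma}\label{wolff}
Let $\mu$ be a nonzero finite positive measure of compact support in
$\R^n$, let $d\mu_k=e^{k\cdot y}d\mu$, and let $B\subset\R^n$ be a
convex body. Then there are points $k_i\in B$ and pairwise disjoint
convex bodies $E_i$ such that
\[
\mu_{k_i}(E_i)\ge\tfrac12\mu_{k_i}(\R^n),\qquad
\sum_i|E_i|^{-1}\ge c_n|B| ,
\]
where $c_n>0$ depends only on $n$.
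\end{lemma}

\subsection*{Proof of Theorem~\ref{ucthm}}
Let $\delta=\eta^3/200$. For $|\kappa|\le\delta$ put
\[
\phi_\kappa=\phi+\kappa\cdot x,\qquad v_\kappa=e^{\phi_\kappa/h}U,
\qquad w_\kappa(y)=(Qv_\kappa)(\cdot,hy).
\]
Then $w_\kappa$ is supported in $|y|\le1/h$, and
\begin{equation}\label{d.3}
w_\kappa=e^{\kappa\cdot y}w_0 .
\end{equation}
Call a quantity negligible if it is $O(e^{-4\delta/h})$, uniformly in
$\kappa$. By \eqref{d.1}, the norms of $v_\kappa$ in $H^1(\R^{1+n})$,
and hence in $L^q(\R^n;\cH)$, are $O(h^{-1}e^{\delta/h})$. They become
negligible when multiplied by $h^{-C}e^{-\eta^3/4h}$, for any $C$. In
particular, $\|(I-\Theta)w_\kappa\|_2$ is negligible if $\iota=0$, by
Lemma~\ref{error}. If $\iota=1$ it is zero.

Let $Z_j=hD_{x_j}+i\partial_j\phi_\kappa$ for $0\le j\le n$. Multiplying
\eqref{d.2} by $-h^2e^{\phi_\kappa/h}$ gives
\begin{multline}\label{d.4}
\sum Z_jg^{jk}Z_kv_\kappa
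=ih\sum(a_jZ_j+Z_jb_j)v_\kappa+h^2Vv_\kappa\\
-h^2e^{\phi_\kappa/h}R-ih\sum Z_j(e^{\phi_\kappa/h}R_j).
\end{multline}
We apply $Q$ and move it to the right, one factor at a time. All the
functions involved are supported in $|X|\le\eta/2$. On such functions
$QZ_j=\zeta_jQ$ for $j\ge1$. By Lemma~\ref{error},
$QZ_0-\zeta_0Q$ has norm $O(e^{-\eta^3/4h})$ on $\cH$. Similarly, for
each coefficient $c=\sum c_l(x)t^l$ and almost every $x$,
\[
\Bigl|Q(cf)-\sum_lc_l(x)\sT^lQf\Bigr|
\lesssim e^{-\eta^3/4h}\Bigl(\sum_l|c_l(x)|\Bigr)|f| .
\]
By H\"older's inequality, the errors from $a_j$ and $V$ are negligible
in $L^{q'}\subset H^{-1}$. The errors from $g^{jk}$ and $b_j$ are
negligible in $L^2$ before the outer factor $\zeta_j$ is applied, and
hence in $H^{-1}$ afterwards. The last two terms of \eqref{d.4} also
give negligible contributions in $H^{-1}$, since
$\phi_\kappa\le-5\delta$ on their supports.

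Put $\cV_h(y)=h^2\cV(hy)$ and $\cW_h(y)=h\cW(hy)$. These have the same
$L^{n/2}$ and $L^n$ norms as $\cV$ and $\cW$. We have shown that
$Pw_\kappa=f_0+\sum_{j\ge1}D_jf_j+e$, where $h^{-1/4}\|e\|_{H^{-1}}$ is
negligible and
\[
|f_0|\le\cV_h|w_\kappa|+C_n\cW_h\bigl(|w_\kappa|+|\nabla w_\kappa|\bigr),
\qquad|f_j|\le\cW_h|w_\kappa|\quad(j\ge1).
\]
By \eqref{i.8} and H\"older's inequality,
\[
\|\cV_hw_\kappa\|_{q'}+\|\cW_hw_\kappa\|_2
\le\bigl(\|\cV\|_{n/2}+\|\cW\|_n\bigr)\|w_\kappa\|_q .
\]
Since $\|w_\kappa\|_q<\infty$, these terms can be absorbed into the left
side of \eqref{m.4}. Let
\[
F=|w_0|+|\nabla w_0|,\qquad
\cM(\kappa)=\|\cW_he^{\kappa\cdot y}F\|_{q'} .
\]
By \eqref{d.3}, $|w_\kappa|+|\nabla w_\kappa|\approx e^{\kappa\cdot y}F$.
So for all $|\kappa|\le\delta$ and all $E$ of finite measure,
\begin{equation}\label{d.5}
\|w_\kappa\|_q+(1+|E|)^{-\frac1{n+2}}\|e^{\kappa\cdot y}F\|_{L^2(E)}
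\lesssim\cM(\kappa)+e^{-4\delta/h}.
\end{equation}

We claim that for every sufficiently small $h$
\begin{equation}\label{d.6}
\cM(\kappa)\le e^{-4\delta/h}\quad\text{for some }|\kappa|\le\delta .
\end{equation}
Suppose that this fails along a sequence $h\to0$. For these $h$ the
right side of \eqref{d.5} is $O(\cM(\kappa))$ for every $\kappa$. Apply
Lemma~\ref{wolff} with $d\mu=(\cW_hF)^{q'}dy$ and
$B=\{|k|\le q'\delta\}$, and write $k_i=q'\kappa_i$. Since
$1/q'=1/n+1/2$,
\[
\cM(\kappa_i)\le2\|\cW_h\|_{L^n(E_i)}\|e^{\kappa_i\cdot y}F\|_{L^2(E_i)}
\lesssim\|\cW_h\|_{L^n(E_i)}(1+|E_i|)^{\frac1{n+2}}\cM(\kappa_i).
\]
As $0<\cM(\kappa_i)<\infty$, it follows that
\begin{equation}\label{d.7}
\int_{hE_i}\cW^n\,dx\gtrsim(1+|E_i|)^{-\frac n{n+2}},
\end{equation}
uniformly in $h$ and $i$. Fix $K\ge1$. If $|E_i|\le K$, then
$|hE_i|\le h^nK$. For small $h$ this contradicts \eqref{d.7}, because
$\cW^n$ is integrable. So for small $h$ all the $|E_i|$ exceed $K$. The
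sets are disjoint, and summing \eqref{d.7} gives
\[
\|\cW\|_n^n\gtrsim K^{\frac2{n+2}}\sum_i|E_i|^{-1}
\gtrsim K^{\frac2{n+2}}\delta^n .
\]
This is false for large $K$, which proves \eqref{d.6}.

With $\kappa$ as in \eqref{d.6}, we obtain from \eqref{d.3} and
\eqref{d.5} that
$\|w_0\|_q\le e^{\delta/h}\|w_\kappa\|_q\lesssim e^{-3\delta/h}$. We
return to the variable $x$ and use H\"older's inequality on $|x|\le1$.
The result is
\[
\|Qe^{\phi/h}U\|_{L^2(\R^{1+n})}\lesssim e^{-2\delta/h}
\quad\text{for all small }h .
\]
By Lemma~\ref{PL} in the appendix, $U=0$ where $\phi>-2\delta$. Thus $u$
vanishes near the origin. \qed

\subsection*{Proof of Corollary~\ref{cone}}
After mollifying in $t$ and shrinking $T$ slightly, we may assume that
$u\in H^1_{loc}$. In local coordinates, after multiplication by the
volume density, both equations satisfy \eqref{i.3}--\eqref{i.5}. Let
\[
S(x)=\min\bigl(T,\ \inf\{|t|:(t,x)\in\supp u\}\bigr).
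\]
Given $\e>0$ and a point of $\Omega$, choose a chart centered there in
which lengths for $g$ and Euclidean lengths agree up to a factor
$1+\e$. Let $c=1+2\e$ for the wave equation and $c=\e$ for the
Schr\"odinger equation. We claim that
\begin{equation}\label{d.8}
S(x')\ge S(x)-c|x-x'|
\end{equation}
for $x,x'$ near the center.

If not, there are $(t',x')\in\supp u$ and $s\le2c|x-x'|$ with
$c|x-x'|<s<S(x)-|t'|$. For small $\sigma>0$ the function
\[
\Psi(t,z)=s-c|z-x|-\bigl((t-t')^2+\sigma^2\bigr)^{1/2}
\]
is positive at $(t',x')$. The set $\{\Psi\ge0\}$ is compact, lies over
the chart, and is contained in $|t|<S(x)$. So $\Psi$ attains a positive
maximum on $\supp u$, at a point with $z\ne x$. There $\Psi$ is smooth,
$|\partial_t\Psi|<1$ and $|d_z\Psi|_g\ge c/(1+\e)$. Its level set is
therefore non-characteristic, contradicting Theorem~\ref{ucthm}.

Integrating \eqref{d.8} along curves and letting $\e\to0$, we see that
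$S$ is $1$-Lipschitz for $d_g$ in the wave case, and constant in the
Schr\"odinger case. Since $S=T$ on $\cO$, the corollary follows. \qed

\section{The Gel'fand problem on compact manifolds}

Eigenfunctions of $H$ need not be bounded, so we use a form of the
boundary control method which avoids point values. It is based on the
algebra generated by distance functions, as in Belishev and
Demchenko~\cite{BD}. For $\rho\in C_0^\infty(\R)$ let
\[
C_\rho=\int\rho(t)\cos(t\sqrt H)\,dt .
\]
This operator maps $L^2(M)$ into the domain of $H$, and
$HC_\rho=-C_{\rho''}$.

\begin{lemma}\label{control}
Let $\cO$ be a nonempty open subset of $M$ (respectively, of
$\partial M$), and let $f\in L^2(M)$ and $T>0$. Then $f=0$ on
$\{d(\cdot,\cO)<T\}$ if and only if $C_\rho f=0$ on $\cO$ (respectively,
$NC_\rho f=0$ on $\cO$) for all $\rho\in C_0^\infty((-T,T))$.
\end{lemma}

\begin{proof}
If $f$ vanishes on this set, then $C_\rho f$ and $HC_\rho f$ vanish near
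$\overline\cO$ by Lemma~\ref{speed}. This gives one implication.

For the other, let $\rho_\e$ be an approximate identity supported in
$(-\e,\e)$, and let $u(t)=C_{\rho_\e(t-\cdot)}f$. This is a smooth
function of $t$ with values in the domain of $H$, and
$\partial_t^2u+Hu=0$. If $\cO$ is open in $M$, we apply
Corollary~\ref{cone} in the interior $M^\circ$ for $|t|<T-\e$. If $\cO$
is open in $\partial M$, we attach an exterior collar to $M^\circ$ along
$\cO$, extend $g$ smoothly, and extend $A$, $V$ and $u$ by zero. Since
$u(t)\in H^1_0$ and $Nu(t)=0$ on $\cO$, \eqref{i.6} shows that the
extension solves the wave equation for $|t|<T-\e$. It vanishes on the
collar, so the corollary applies again. In both cases $u(0)=0$ on
$\{d(\cdot,\cO)<T-\e\}$. Since $u(0)\to f$ as $\e\to0$, the lemma
follows.
\end{proof}

\subsection*{Proof of Theorem~\ref{invthm}}
Let $\cU:L^2(M_1)\to L^2(M_2)$ be the unitary operator with
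$\cU e_k^1=e_k^2$. By \eqref{i.7}, $\cU H_1=H_2\cU$. Since $N_i$ is
continuous in the graph norm of $H_i$, we also have $N_2\cU u=N_1u$ on
$\Gamma$ for all $u$ in the domain of $H_1$.

We regard functions as multiplication operators. Let $\cB$ be the set of
$f\in C(M_1)$ such that $\tilde f=\cU f\cU^*$ belongs to $C(M_2)$. It is
a closed subalgebra which contains the constants and is invariant under
conjugation. Consider pairs of nonempty open sets $(\cO_1,\cO_2)$ of two
kinds:
\begin{itemize}
\item[(a)] $\cO_1=\cO_2\subset\Gamma$;
\item[(b)] $\cO_1=\{f<1\}$ and $\cO_2=\{\tilde f<1\}$, with $f\in\cB$
real.
\end{itemize}
In case (b) the spectral theorem gives
$\cU\mathbf 1_{\cO_1}=\mathbf 1_{\cO_2}\cU$. So in both cases
Lemma~\ref{control} shows that $\cU$ maps
$L^2(\{d_1(\cdot,\cO_1)\ge T\})$ onto $L^2(\{d_2(\cdot,\cO_2)\ge T\})$
for all $T>0$. Integrating the corresponding projections in $T$, we get
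\begin{equation}\label{g.1}
\cU\,d_1(\cdot,\cO_1)\,\cU^*=d_2(\cdot,\cO_2).
\end{equation}
Shrinking the sets in (a) to a point gives
\begin{equation}\label{g.2}
\cU\,d_1(\cdot,z)\,\cU^*=d_2(\cdot,z),\qquad z\in\Gamma .
\end{equation}

We next show that $\cB=C(M_1)$. Say that $x\in M_1$ is \emph{resolved}
if $\cB$ separates $x$ from every other point. In that case compactness
gives real $f\in\cB$ for which $\{f<1\}$ is an arbitrarily small
neighborhood of $x$. So $d_1(\cdot,x)\in\cB$ by \eqref{g.1}. Let $S$ be
the interior of the set of resolved points of $M_1^\circ$.

The set $S$ is not empty. Indeed, let $x$ be at small distance $s>0$
along the normal geodesic from $z\in\Gamma$. Suppose that $\cB$ does not
separate $x$ from $x'$. By \eqref{g.2}, $x$ and $x'$ have the same
distance to each point of $\Gamma$. In particular $d_1(x',z)=s$, so the
boundary points nearest to $x'$ lie in $\Gamma$. Hence $z$ is one of
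them, and $x'=x$. The smallness required of $s$ is locally uniform in
$z$.

The set $S$ is also closed in $M_1^\circ$. To see this, let $B$ be a
small ball centered at a point of $\overline S\cap M_1^\circ$. Suppose
that $\cB$ does not separate $x\in B$ from $x'$. Then
$d_1(x,y)=d_1(x',y)$ for all $y$ in the nonempty open set $S\cap B$.
Thus $x'$ is close to $x$, and differentiating the squared distances in
$y$ gives $\exp_y^{-1}x=\exp_y^{-1}x'$. So $x'=x$, and $B\subset S$.

It follows that $S=M_1^\circ$. The functions $d_1(\cdot,x)$,
$x\in M_1^\circ$, separate the points of $M_1$, so $\cB=C(M_1)$ by the
Stone--Weierstrass theorem. By symmetry, $f\mapsto\tilde f$ is an
isomorphism onto $C(M_2)$. Hence $\tilde f=f\circ\Phi$ for a
homeomorphism $\Phi:M_2\to M_1$. Shrinking the sets in (b) to points, we
see from \eqref{g.1} that $\Phi$ preserves distances. By the
Myers--Steenrod theorem it is a smooth isometry of the interiors. It
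maps normal geodesics to normal geodesics, so it is smooth up to the
boundary. By \eqref{g.2} it fixes $\Gamma$.

We now use $\Phi$ to identify both manifolds with one manifold $M$. Then
$\cU$ commutes with $C(M)$, so it is multiplication by a function
$\vartheta$ with $|\vartheta|=1$. It preserves the form domain $H^1_0$,
so $\vartheta\in H^1_{loc}(M^\circ)$. The one-form
$A'=A_2-i\bar\vartheta\,d\vartheta$ is real and locally in $L^2$. Apply
the identity $\fq_2(\vartheta u,\vartheta u)=\fq_1(u,u)$ to
$u=e^{is\psi}\varphi$, where $\varphi,\psi\in C_0^\infty(M^\circ)$ are
real. This gives
\[
\int\bigl(|s\,d\psi+A'|^2+V_2\bigr)\varphi^2
=\int\bigl(|s\,d\psi+A_1|^2+V_1\bigr)\varphi^2,\qquad s\in\R .
\]
The terms linear in $s$ show that $A'=A_1$, and the constant terms then
show that $V_2=V_1$. In particular $\vartheta\in W^{1,n}(M)$.

It remains to find $\vartheta|_\Gamma$. Multiplication by $\vartheta$ is
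bounded on $H^1(M)$, and $\fq_2(\vartheta u,\vartheta v)=\fq_1(u,v)$
there. Let $\varphi\in C^\infty(M)$ have boundary values in
$C_0^\infty(\Gamma)$. Then
\[
\langle N_2e_k^2,\vartheta\varphi\rangle
=\langle N_1e_k^1,\varphi\rangle=\langle N_2e_k^2,\varphi\rangle .
\]
Let $\psi$ be the component of $(\vartheta-1)\varphi$ orthogonal to
$H^1_0$ for the inner product $\fq_2+\lambda$, with $\lambda$ large. By
\eqref{i.6},
$0=\langle N_2e_k^2,\psi\rangle=-(\lambda+\lambda_k^2)(e_k^2,\psi)$ for
all $k$, where $\lambda_k^2$ denotes the $k$-th eigenvalue of $H_2$.
Thus $\psi=0$ and $(\vartheta-1)\varphi\in H^1_0$. This means that
$\vartheta=1$ on $\Gamma$. \qed

\section{Sharpness of the hypotheses}

A solution of an elliptic equation is a time-independent solution of the
corresponding wave and Schr\"odinger equations. Elliptic counterexamples
therefore apply to Theorem~\ref{ucthm} and Corollary~\ref{cone}.

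Koch and Tataru~\cite{KT02} constructed nonzero compactly supported
solutions of $\Delta u=Vu$ with $V\in L^p$, for each $p<n/2$, and of
$\Delta u=a\cdot\nabla u$ with $a\in L^p$, for each $p<n$.
Mandache~\cite{Ma} constructed a nonzero solution, supported in a
half-space, of a divergence form elliptic equation whose coefficients
are H\"older continuous of every order less than one. So the Lipschitz
condition and the exponents $n$ and $n/2$ in \eqref{i.4} cannot be
lowered. Nor can analyticity in $t$ be replaced by smoothness, by the
examples of Alinhac and Baouendi~\cite{AB}.

\subsection*{Some remarks}
The proof in \S4 also covers interior data. Let $M_1$ and $M_2$ be
closed and connected, and suppose that the eigenvalues agree and that
$e_k^1=e_k^2$ on a common nonempty open set $\cO$. In (a) we now take
open subsets of $\cO$. Then \eqref{g.2} holds for $z\in\cO$, so these
points are resolved, and the rest of the argument is unchanged. The
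equality $\vartheta=1$ on $\cO$ follows from
$\vartheta e_k^1=e_k^1$ there.

We have not treated $n=2$. Also, \eqref{d.6} was proved by
contradiction, and we do not obtain stability estimates like those in
\cite{BKL} and \cite{LL}.

\section{Appendix: Removal of the cut-off and finite propagation speed}

The first lemma is due to Tataru~\cite{T95} and
H\"ormander~\cite{Ho97}.

\begin{lemma}\label{PL}
Let $U\in L^2(\R^{1+n})$ have compact support and let $\phi$ be smooth
and real. If $\|Qe^{\phi/h}U\|_{L^2}=O(e^{-c/h})$ as $h\to0$, then $U=0$
where $\phi>-c$.
\end{lemma}

\begin{proof}
Let $\hat f\in C_0^\infty(\R^{1+n})$ and put
$F(z)=\int e^{z(\phi+c)}Uf\,dX$. This function is entire, of exponential
type, and bounded on the imaginary axis. It is also bounded on the
positive axis, because
\[
F(1/h)=e^{c/h}\int(Qe^{\phi/h}U)\,Q^{-1}f\,dX
\]
and $\|Q^{-1}f\|_{L^2}$ stays bounded as $h\to0$. By the
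Phragm\'en--Lindel\"of theorem in two quadrants, $F$ is bounded for
$\operatorname{Re}z\ge0$. Now $F$ is the Laplace transform of the
push-forward of $Uf\,dX$ under $\phi+c$. By the Paley--Wiener theorem,
this measure is supported in $(-\infty,0]$. Thus
$\int\beta(\phi+c)Uf\,dX=0$ for all $\beta\in C_0^\infty((0,\infty))$.
The functions $f$ are dense in $L^2$, so the lemma follows.
\end{proof}

\begin{lemma}\label{speed}
Let $H$ be as in Theorem~\ref{invthm} and $f\in L^2(M)$. Then
$\cos(t\sqrt H)f$ is supported within distance $|t|$ of $\supp f$.
\end{lemma}

\begin{proof}
For smooth $A$ and $V$ this follows from the usual energy inequality. In
general, approximate $A$ in $L^n$ and $V$ in $L^{n/2}$ by smooth real
coefficients. By Sobolev's inequality the forms converge in norm on
$H^1_0\times H^1_0$. The corresponding operators $H_k$ are therefore
bounded below by a common constant $-C$ and converge to $H$ in the norm
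resolvent sense. The function $\cos(t\sqrt\lambda)$ is bounded and
continuous on $[-C,\infty)$, so $\cos(t\sqrt{H_k})f\to\cos(t\sqrt H)f$
in $L^2$. The support property passes to the limit.
\end{proof}

\end{document}
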